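\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathsf{K}'}
\newcommand{\T}{\mathsf{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\nn}{\bm{\nu}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Isoperimetric Inequalities for the Neumann--Poincar\'e Operator\\ in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
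\maketitle

\begin{abstract}
We prove that, in every dimension $n\geq3$, the sum of the $N$ largest nontrivial Neumann--Poincar\'e eigenvalues of a bounded Lipschitz domain is at least the corresponding sum for a ball. Equality for a single $N$ forces the domain to be an ellipsoid. It follows that the ball is the only minimizer of the first nontrivial eigenvalue and of every Schatten norm that is finite on the ball, as Miyanishi and Suzuki conjectured for smooth surfaces in $\R^3$. Both inequalities hold with a remainder that is quadratic in the Fraenkel asymmetry and uniform over all domains. The proof regards harmonic gradients as solutions of the Hodge--Dirac system and measures their Cauchy data in the non-local inner product of the single-layer operator. Sharp bounds for polarization tensors of every order and for the Cosserat spectrum are obtained in the same way.
\end{abstract}

\section{Introduction}
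We study how the spectrum of the Neumann--Poincar\'e operator
\begin{equation}\label{eq:NP}
\K a(x):=\frac{1}{|S^{n-1}|}\,\mathrm{p.v.}\!\int_\Gamma\frac{(x-y)\cdot\nn(x)}{|x-y|^n}\,a(y)\dd\sigma(y),\qquad x\in\Gamma,
\end{equation}
depends on the shape of $\Gamma=\partial\Omega$. Throughout, $n\geq3$ and $\Omega\subset\R^n$ is a bounded connected Lipschitz domain with outward unit normal $\nn$. Its topology is arbitrary, and $\Gamma$ need not be connected.

The operator $\K$ is self-adjoint in $H^{-1/2}(\Gamma)$ for the inner product defined by the single-layer operator. We denote its max--min values by
\[
\tfrac12=\lambda_0>\lambda_1(\Omega)\geq\lambda_2(\Omega)\geq\cdots .
\]
They list the eigenvalues above the essential spectrum, with multiplicity. If there are only finitely many of these, the remaining $\lambda_j$ equal the top of the essential spectrum. The $\lambda_j$ are invariant under similarities. For a ball we call them $\beta_j$. They take the values
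\begin{equation}\label{eq:ball}
\frac{n-2}{2(2l+n-2)}\quad\text{with multiplicity}\quad h_l:=\frac{2l+n-2}{l}\binom{l+n-3}{n-2},\qquad l\geq1 .
\end{equation}
In $\R^3$ the sequence starts with $\frac16$ three times and $\frac1{10}$ five times.

Y.~Miyanishi and T.~Suzuki \cite{MS} made two conjectures about smooth simply connected closed surfaces in $\R^3$. In our normalization they read
\begin{align}
\lambda_1(\Omega)&\geq\tfrac16,\tag{C1}\label{C1}\\
\|\K\|_{\mathfrak S_s(L^2(\Gamma))}^s&\geq 2^{-s}(1-2^{1-s})\,\zeta(s-1),\qquad s>2,\tag{C2}\label{C2}
\end{align}
in both cases with equality only for spheres. Here $\|\cdot\|_{\mathfrak S_s}$ is the $\ell^s$ norm of the singular values, and the right-hand sides are the values for the sphere. We prove both conjectures in a stronger form.

\subsection{Related work}
The self-adjoint theory of $\K$ goes back to Poincar\'e and is presented by D.~Khavinson, M.~Putinar and H.~S.~Shapiro in \cite{KPS}. An equivalent operator on harmonic gradients is familiar from magnetostatics \cite{FP}. On Lipschitz boundaries the spectrum in $L^2(\Gamma)$ can behave much worse than in $H^{-1/2}(\Gamma)$ \cite{CS}, which is why we define the $\lambda_j$ in the latter space.

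The evidence for \eqref{C1} and \eqref{C2} is of three kinds. E.~Martensen \cite{Mar} proved that on an ellipsoid in $\R^3$ the $2l+1$ eigenvalues of degree $l$ add up to $\frac12$. K.~Ando, H.~Kang, Y.~Miyanishi and E.~Ushikoshi \cite{AKMU} showed that these cluster sums are stationary at the sphere, and they raised the question of whether Martensen's identity persists for other shapes; see also \cite{DLLM}. Finally, Miyanishi \cite{Miy} found a Weyl law whose constant involves the Willmore energy and is smallest for the sphere. We know of no earlier inequality that compares the higher eigenvalues of a general domain with those of the ball.

The first cluster is special. The demagnetizing tensor of any body has trace one \cite{BM}, and the bare inequality \eqref{C1} follows from this classical fact and the min--max principle. The same fact underlies the trace bound for the polarization tensor \cite{Lip,CV}. H.~Kang and G.~W.~Milton \cite{KM} and L.~P.~Liu \cite{Liu} settled the associated equality problem with the help of the theorem of Dive and Nikliborc \cite{Dive,Nik,DF} on quadratic Newton potentials. We use that theorem as well.

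Our method comes from the work of E.~Schulz and R.~Hiptmair \cite{SH} on first-kind boundary integral equations for the Dirac operator. They showed that the boundary theory of the full Hodge--Dirac system takes its natural form when all traces are measured in the non-local inner products of the single-layer operator. They also pointed out a symmetry that permutes the components of a solution. We combine these inner products with the whole group of such symmetries. The algebra involved, namely the module structure and the dimension of the spaces of polynomial solutions, is standard in Clifford analysis \cite{BDS}.

\subsection{Our contributions}
Let $\A(\Omega):=\min|\Omega\triangle B|/|\Omega|$ be the Fraenkel asymmetry, the minimum being taken over balls $B$ with $|B|=|\Omega|$. We obtain the following results.
\begin{itemize}
\item[$\triangleright$] Theorem~\ref{thm:sums} states that $\lambda_1+\dots+\lambda_N\geq\beta_1+\dots+\beta_N$ for every $N$. In $\R^3$, Martensen's identity thus survives on all Lipschitz domains as the inequality
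\[
\lambda_1+\dots+\lambda_{L(L+2)}\geq L/2,\qquad L\geq1 .
\]
\item[$\triangleright$] Theorem~\ref{thm:equality} shows that equality for one value of $N$ is possible only for ellipsoids.
\item[$\triangleright$] Theorem~\ref{thm:stability} and Corollary~\ref{cor:schatten} prove \eqref{C1} and \eqref{C2} in all dimensions, with an additional term $c\,\A(\Omega)^2$. The constant $c$ does not depend on $\Omega$, and for $\lambda_1$ the exponent $2$ is optimal.
\item[$\triangleright$] Section~\ref{sec:further} extends the trace bound of \cite{Lip,CV} and its equality case to polarization tensors of every order, for inclusions that conduct better than the background. It also proves the analogue of Theorem~\ref{thm:sums} for the Cosserat spectrum.
\end{itemize}
The central step is Proposition~\ref{prop:equi}. On a finite-dimensional symmetric space of solutions of the Dirac equation, each component of the Cauchy data carries the same total single-layer energy, whatever the domain. The scalar component is the one that governs $\K$.

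\section{Function spaces and traces}
All functions are real-valued. We write $(\cdot,\cdot)_\Omega$ and $\|\cdot\|_\Omega$ for the inner product and norm of $L^2(\Omega)$, also for vector-valued functions. The normal trace of a divergence-free field $E$ is $\gamma_\nu E\in H^{-1/2}(\Gamma)$. Let $G(x)=g_n|x|^{2-n}$ be the fundamental solution of $-\Delta$, and let
\[
\psi(a):=G*(a\dd\sigma),\qquad \Phi_\Omega:=G*1_\Omega
\]
be the single-layer potential of $a$ and the Newton potential of $\Omega$.

We use the following standard facts \cite{Cos,McL}. The map $a\mapsto\psi(a)|_\Gamma$ is an isomorphism from $H^{-1/2}(\Gamma)$ onto $H^{1/2}(\Gamma)$. The non-local inner product
\begin{equation}\label{eq:ip}
(a,b)_{-1/2}:=\int_\Gamma\int_\Gamma G(x-y)\,a(y)\,b(x)\dd\sigma(y)\dd\sigma(x)=\int_{\R^n}\nabla\psi(a)\cdot\nabla\psi(b)\dd x
\end{equation}
induces an equivalent norm on $H^{-1/2}(\Gamma)$. The interior normal derivative of $\psi(a)$ is $(\frac12-\K)a$, so that
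\begin{equation}\label{eq:poincare}
\big((\tfrac12-\K)a,b\big)_{-1/2}=(\nabla\psi(a),\nabla\psi(b))_\Omega .
\end{equation}
Hence $\K$ is self-adjoint and $0\leq\frac12-\K\leq1$. The kernel of $\frac12-\K$ is spanned by the density whose potential equals $1$ in $\Omega$. Its orthogonal complement is the space $H^{-1/2}_*(\Gamma)$ of densities with zero mean.

If $E$ is a divergence-free polynomial field, then $\dv(1_\Omega E)=-\gamma_\nu E\dd\sigma$. Therefore
\begin{equation}\label{eq:volume}
\psi(\gamma_\nu E)(y)=-\dv\big(G*(1_\Omega E)\big)(y)=\int_\Omega\nabla_xG(x-y)\cdot E(x)\dd x .
\end{equation}

\section{Eigenvalue problems}
We transfer the eigenvalue problem for $\K$ to a space on which polynomial test fields are easy to handle.

\subsection{Harmonic gradients}
Let $\G:=\{\nabla u: u\in H^1(\Omega),\ \Delta u=0\}$, a closed subspace of $L^2(\Omega)^n$. Define $\T:\G\to\G$ by
\begin{equation}\label{eq:T}
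\T E:=\nabla\psi(\gamma_\nu E)|_\Omega,\qquad\text{so that}\qquad(\T E,E)_\Omega=\|\gamma_\nu E\|_{-1/2}^2 .
\end{equation}

\begin{lemma}\label{lem:T}
The operator $\T$ is self-adjoint and invertible, $0\leq\T\leq1$, and its min--max values are $\mu_j=\frac12-\lambda_j(\Omega)$, $j\geq1$. For every $E\in\G$ there is $a\in H^{-1/2}_*(\Gamma)$ such that
\begin{equation}\label{eq:extension}
\nabla\psi(a)=E\ \text{ in }\Omega,\qquad \|\nabla\psi(a)\|_{\R^n}^2\leq\mu_1^{-1}\|E\|_\Omega^2 .
\end{equation}
\end{lemma}
\begin{proof}
Every harmonic function in $H^1(\Omega)$ is a single-layer potential. Hence $\mathsf Wa:=\nabla\psi(a)|_\Omega$ defines an isomorphism $\mathsf W:H^{-1/2}_*(\Gamma)\to\G$. Green's formula gives $(\mathsf Wa,E)_\Omega=(a,\gamma_\nu E)_{-1/2}$, so $\mathsf W^*=\gamma_\nu$ and $\T=\mathsf W\mathsf W^*$. By \eqref{eq:poincare}, $\mathsf W^*\mathsf W=\frac12-\K$ on $H^{-1/2}_*(\Gamma)$. These two operators are unitarily equivalent by polar decomposition. Finally, $\|\mathsf Wa\|_\Omega^2\geq\mu_1\|a\|_{-1/2}^2$, which is \eqref{eq:extension} for $a=\mathsf W^{-1}E$.
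\end{proof}

Applying \eqref{eq:volume} to the constant fields $e_1,\dots,e_n$, we find
\begin{equation}\label{eq:const}
\T e_i=-\nabla\partial_i\Phi_\Omega .
\end{equation}
Let $\G_L\subset\G$ consist of the gradients of harmonic polynomials of degree at most $L$, and let $\PP_L$ be the orthogonal projection onto $\G_L$. We put
\begin{equation}\label{eq:counts}
r_L:=\binom{L+n-2}{n-1},\qquad N_L:=\dim\G_L=\sum_{l=1}^Lh_l=r_{L+1}+r_L-1,\qquad N_0:=0 .
\end{equation}

\subsection{The ball}
Suppose that $\Omega$ is the unit ball and $u$ is a homogeneous harmonic polynomial of degree $l\geq1$. Then $\gamma_\nu\nabla u=lu$ and $\psi(u)=u/(2l+n-2)$ in $\Omega$. Thus
\begin{equation}\label{eq:Tball}
\T\nabla u=\frac{l}{2l+n-2}\,\nabla u .
\end{equation}
These fields span a dense subspace of $\G$, which confirms \eqref{eq:ball}. Summing the eigenvalues of $\T$ up to degree $L$ gives
\begin{equation}\label{eq:ballsum}
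\sum_{j=1}^{N_L}\big(\tfrac12-\beta_j\big)=\sum_{l=1}^L\binom{l+n-3}{n-2}=r_L .
\end{equation}

\subsection{Ritz values}
The following elementary lemma does not require a discrete spectrum.

\begin{lemma}\label{lem:ritz}
Let $0\leq\mathsf A\leq1$ be a self-adjoint operator in an infinite-dimensional Hilbert space, with min--max values $\mu_j$. Let $\PP$ be an orthogonal projection of rank $N$, and let $\theta_1\leq\dots\leq\theta_N$ be the eigenvalues of $\PP\mathsf A\PP$ on its range. Then $\theta_j\geq\mu_j$, and every unit vector $e$ in the range of $\PP$ satisfies
\[
\|(1-\PP)\mathsf Ae\|^2\leq2\sum_{j=1}^N(\theta_j-\mu_j).
\]
\end{lemma}
\begin{proof}
The first claim is the min--max principle. Write $(1-\PP)\mathsf Ae=\rho f$ with $\|f\|=1$, and assume that $\rho>0$. Note that $\rho\leq1$. Complete $e$ to an orthonormal basis of the range of $\PP$, and replace $e$ by $e\cos t-f\sin t$. The trace of $\mathsf A$ on the new subspace is at most $\sum\theta_j-\rho\sin2t+\sin^2t$. By the first claim it is at least $\sum\mu_j$. The choice $\tan t=\rho$ gives $\sum(\theta_j-\mu_j)\geq\rho^2/(1+\rho^2)\geq\rho^2/2$.
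\end{proof}

\section{Cauchy data for the Dirac operator}
Let $\Lambda$ be the exterior algebra of $\R^n$, with orthonormal basis $e_I$, $I\subset\{1,\dots,n\}$. We equip it with the associative Clifford product determined by
\[
e_ie_j+e_je_i=-2\delta_{ij},\qquad e_I=e_{i_1}\cdots e_{i_k}\quad\text{for }I=\{i_1<\dots<i_k\}.
\]
For $U\in\Lambda$ we write $U_I$ for its coordinates, $U_0\in\R$ for its scalar part and $U_1\in\R^n$ for its vector part. For $v\in\R^n$ we have
\begin{equation}\label{eq:algebra}
|vU|=|v|\,|U|,\qquad (vU)_0=-v\cdot U_1,\qquad |Ue_I|=|U|,\qquad(Ue_I)_0=\pm U_I .
\end{equation}
The Hodge--Dirac operator is $\D:=\mathbf d+\bm\delta=\sum_ie_i\partial_i$, where the $e_i$ multiply from the left. It is formally symmetric, and $\D^2=-\Delta$.

\subsection{Polynomial solutions}
Let $\M_L$ be the space of $\Lambda$-valued polynomials $U$ of degree at most $L-1$ with $\D U=0$. We give it the inner product of $L^2(\Omega)$.

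\begin{lemma}\label{lem:module}
We have $\G_L\subset\M_L$ and $\dim\M_L=2^nr_L$. Each map $U\mapsto Ue_I$ is an isometry of $\M_L$ onto itself. If $U\in\M_L$, then its coordinates are harmonic and $\dv U_1=0$.
\end{lemma}
\begin{proof}
For harmonic $u$, the field $\nabla u=\D u$ satisfies $\D\nabla u=0$. Set $\D'=\sum_{i<n}e_i\partial_i$. The equation $\D U=0$ is equivalent to $\partial_nU=e_n\D'U$. Its polynomial solutions are therefore $U=\exp(x_ne_n\D')V$, where $V=U|_{x_n=0}$ is an arbitrary $\Lambda$-valued polynomial in $n-1$ variables. The series terminates and preserves the degree. This gives the dimension, since $r_L$ counts the monomials of degree at most $L-1$ in $n-1$ variables.

By associativity $\D(Ue_I)=(\D U)e_I$, and \eqref{eq:algebra} gives the isometry. The last assertions follow from $\D^2=-\Delta$ and $(\D U)_0=-\dv U_1$.
\end{proof}

\subsection{The non-local norm of the Cauchy data}
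The Cauchy data of $U$ are collected in the Clifford product $\nn U$ on $\Gamma$. The single-layer inner product turns the passage to Cauchy data into an isometry.

\begin{lemma}\label{lem:isometry}
For every $U\in\M_L$,
\begin{equation}\label{eq:isometry}
\|U\|_\Omega^2=\sum_I\|(\nn U)_I\|_{-1/2}^2=\sum_I\|\gamma_\nu(Ue_I)_1\|_{-1/2}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Since $\D U=0$, we have $\D(1_\Omega U)=-\nn U\dd\sigma$ in the sense of distributions. Let $\mathcal F$ be the unitary Fourier transform. The first identity in \eqref{eq:algebra}, applied to real and imaginary parts, gives
\[
|\xi|\,|\mathcal F(1_\Omega U)(\xi)|=|\mathcal F(\nn U\dd\sigma)(\xi)| .
\]
By \eqref{eq:ip}, $\|a\|_{-1/2}^2=\int|\xi|^{-2}|\mathcal F(a\dd\sigma)|^2\dd\xi$. Plancherel's theorem now yields the first equality. The second follows from $(\nn U)_I=\pm(\nn Ue_I)_0=\mp\nn\cdot(Ue_I)_1$.
\end{proof}

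\subsection{Symmetry and equipartition}
The $2^n$ terms in \eqref{eq:isometry} differ for an individual solution. They agree after summation over a basis.

\begin{proposition}\label{prop:equi}
Let $\mathcal B$ be an orthonormal basis of $\M_L$. Then
\begin{equation}\label{eq:equi}
\boxed{\ \sum_{U\in\mathcal B}\|\gamma_\nu U_1\|_{-1/2}^2=r_L\ }\qquad\text{and}\qquad\sum_{U\in\mathcal B}\|U_0\|_\Omega^2=r_L .
\end{equation}
\end{proposition}
\begin{proof}
The first sum is the trace of a quadratic form on $\M_L$, so it does not depend on $\mathcal B$. Denote it by $\tau$. By Lemma~\ref{lem:module}, $\mathcal Be_I$ is an orthonormal basis for every $I$. Summing over $I$ and using \eqref{eq:isometry}, we obtain
\[
2^n\tau=\sum_{U\in\mathcal B}\sum_I\|\gamma_\nu(Ue_I)_1\|^2_{-1/2}=\sum_{U\in\mathcal B}\|U\|_\Omega^2=2^nr_L .
\]
The second identity follows in the same way from $\|U\|_\Omega^2=\sum_I\|(Ue_I)_0\|_\Omega^2$.
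\end{proof}

\begin{remark}
For $n=3$, right multiplication by $e_1e_2e_3$ is, up to signs, the exchange of components that relates the two boundary value problems of \cite{SH}. The other right multiplications do not map forms of a fixed degree to forms of a fixed degree. In particular they do not preserve $\G_L$, and this is why we pass to the full Dirac system.
\end{remark}

\section{Eigenvalue sums}
The number $r_L$ has now appeared twice: in \eqref{eq:ballsum} for the ball, and in \eqref{eq:equi} for an arbitrary domain. We compare the two.

\begin{lemma}\label{lem:trace}
Let $\mathcal B'$ be an orthonormal basis of the orthogonal complement of $\G_L$ in $\M_L$. Then
\begin{equation}\label{eq:trace}
\tr(\PP_L\T\PP_L)=r_L-\sum_{U\in\mathcal B'}\|\gamma_\nu U_1\|_{-1/2}^2\leq r_L .
\end{equation}
\end{lemma}
\begin{proof}
Complete $\mathcal B'$ by an orthonormal basis of $\G_L$, and use \eqref{eq:T} and \eqref{eq:equi}.
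\end{proof}

\begin{theorem}\label{thm:sums}
For every bounded connected Lipschitz domain $\Omega\subset\R^n$, $n\geq3$, and every $N\geq1$,
\begin{equation}\label{eq:sums}
\boxed{\ \Delta_N:=\sum_{j=1}^N\lambda_j(\Omega)-\sum_{j=1}^N\beta_j\ \geq\ 0 .\ }
\end{equation}
\end{theorem}
\begin{proof}
Lemmas~\ref{lem:T}, \ref{lem:ritz} and \ref{lem:trace}, together with \eqref{eq:ballsum}, give
\begin{equation}\label{eq:chain}
\sum_{j=1}^{N_L}\big(\tfrac12-\lambda_j(\Omega)\big)\leq\tr(\PP_L\T\PP_L)\leq r_L=\sum_{j=1}^{N_L}\big(\tfrac12-\beta_j\big).
\end{equation}
Hence $\Delta_{N_L}\geq0$ for all $L\geq1$, and we set $\Delta_0=0$. For $N_{L-1}<j\leq N_L$ the numbers $\beta_j$ are constant and the $\lambda_j$ do not increase. So $N\mapsto\Delta_N$ is concave on $[N_{L-1},N_L]$. It is nonnegative at both ends and therefore in between.
\end{proof}

Since $\sum\beta_j=\infty$ and the $\lambda_j$ do not increase, \eqref{eq:sums} implies that $\lambda_j(\Omega)>0$ for all $j$.

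\section{Ellipsoids}
We now examine when \eqref{eq:chain} is an equality. We need two classical facts about ellipsoids in $\R^n$.
\begin{itemize}
\item[(E1)] If $\mathcal E$ is an ellipsoid and $p$ is a polynomial of degree $d$, then $G*(1_{\mathcal E}\,p)$ agrees in $\mathcal E$ with a polynomial of degree at most $d+2$. This is Ferrers' theorem; see \cite{Sha}.
\item[(E2)] For every symmetric positive definite matrix $A$ with trace one, there is an ellipsoid $\mathcal E$ centered at the origin such that $\Phi_{\mathcal E}(x)=\mathrm{const}-\frac12x\cdot Ax$ in $\mathcal E$ \cite{DF}.
\end{itemize}

\begin{lemma}\label{lem:ellipsoid}
If $\Omega$ is an ellipsoid, then $\T\G_L\subset\G_L$ and $\tr(\PP_L\T\PP_L)=r_L$ for every $L\geq1$.
\end{lemma}
\begin{proof}
Let $U\in\M_L$. By \eqref{eq:volume} and (E1), $\psi(\gamma_\nu U_1)$ agrees in $\Omega$ with a harmonic polynomial of degree at most $L$. For $U\in\G_L$ this is the first claim. If $U\perp\G_L$, then
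\[
\|\gamma_\nu U_1\|_{-1/2}^2=(U_1,\nabla\psi(\gamma_\nu U_1))_\Omega=0,
\]
and \eqref{eq:trace} gives the second claim.
\end{proof}

For $n=3$ this recovers Martensen's identity. The converse holds as soon as a single $\G_L$ is invariant.

\begin{proposition}\label{prop:rigid}
If $\T\G_L\subset\G_L$ for some $L\geq1$, then $\Omega$ is an ellipsoid.
\end{proposition}
\begin{proof}
We first show that $\Phi_\Omega$ is a quadratic polynomial in $\Omega$. After a translation, $\Omega$ contains the closure of a ball $B_\rho$ centered at the origin. Put $\Omega':=\Omega\setminus B_\rho$. Let $C_l$ be the Gegenbauer polynomial of degree $l$ and index $(n-2)/2$. For a unit vector $e$ and $\hat x=x/|x|$, consider the harmonic functions
\[
P_l(x):=|x|^l\,C_l(e\cdot\hat x),\qquad Q_l(x):=|x|^{2-n-l}\,C_l(e\cdot\hat x).
\]
The generating function of the $C_l$ gives
\begin{equation}\label{eq:generating}
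G(x-te)=g_n\sum_{l\geq0}t^l\,Q_l(x),\qquad |t|<|x| .
\end{equation}

By assumption, $\psi(\gamma_\nu\nabla P_L)$ is a polynomial of degree at most $L$ in $\Omega$. We evaluate it at $y=te$, $|t|<\rho$, by means of \eqref{eq:volume}. By \eqref{eq:Tball}, the integral over $B_\rho$ is also a polynomial of degree at most $L$ in $t$. Inserting \eqref{eq:generating} in the integral over $\Omega'$, we conclude that
\begin{equation}\label{eq:moments}
\int_{\Omega'}\Delta(Q_jP_L)\dd x=2\int_{\Omega'}\nabla Q_j\cdot\nabla P_L\dd x=0\qquad\text{for all }j>L .
\end{equation}

Fix $m\geq3$ and take $j=m+L-2>L$. Dougall's linearization formula \cite[Eq.~18.18.22]{DLMF} states that $C_jC_L=\sum_kc_kC_k$, where $k$ runs through $j-L,j-L+2,\dots,j+L$. All its coefficients are positive, because the index $(n-2)/2$ is positive. In particular $c_m>0$, since $m=j-L+2$. The product $Q_jP_L$ is homogeneous of degree $4-n-m$, so that
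\[
\Delta(Q_jP_L)=|x|^{2-n-m}\sum_kd_k\,C_k(e\cdot\hat x),\qquad d_k=c_k\big[(m+n-4)(m-2)-k(k+n-2)\big].
\]
Here $d_m=-(4m+2n-8)\,c_m\neq0$. Identity \eqref{eq:moments} becomes
\[
\sum_kd_k\int_{\Omega'}|x|^{2-n-m}\,C_k(e\cdot\hat x)\dd x=0\qquad\text{for all }e\in S^{n-1}.
\]
As a function of $e$, the $k$-th integral is a spherical harmonic of degree $k$. Each term therefore vanishes separately, and the term $k=m$ gives $\int_{\Omega'}Q_m\dd x=0$.

By \eqref{eq:generating}, the Taylor series of $\Phi_{\Omega'}$ at the origin has no terms of degree $m\geq3$. The potential $\Phi_{B_\rho}$ is quadratic in $B_\rho$. Since $\Phi_\Omega$ is real analytic in the connected set $\Omega$, it is quadratic there.

The rest is the classical argument of Dive and Nikliborc. The constant matrix $A:=-\nabla^2\Phi_\Omega$ has trace one, and it is positive definite by \eqref{eq:const} and Lemma~\ref{lem:T}. After another translation, $\Phi_\Omega=\mathrm{const}-\frac12x\cdot Ax$ in $\Omega$. Let $\mathcal E$ be the smallest dilate of the ellipsoid in (E2) that contains $\Omega$, and choose $x_0\in\Gamma\cap\partial\mathcal E$. Dilation does not change the Hessian of the potential. Hence the $C^1$ function $\Phi_{\mathcal E\setminus\Omega}=\Phi_{\mathcal E}-\Phi_\Omega$ is constant in $\Omega$, and its gradient vanishes at $x_0$. But $\mathcal E$ lies on one side of its tangent plane at $x_0$. The derivative of $\Phi_{\mathcal E\setminus\Omega}$ at $x_0$ along the outward normal of $\mathcal E$ is thus negative, unless $|\mathcal E\setminus\Omega|=0$. As $\Omega$ is Lipschitz, $\Omega=\mathcal E$.
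\end{proof}

\begin{theorem}\label{thm:equality}
If equality holds in \eqref{eq:sums} for some $N\geq1$, then $\Omega$ is an ellipsoid.
\end{theorem}
\begin{proof}
Let $N_{L-1}<N\leq N_L$. A nonnegative concave function on an interval that vanishes at an interior point vanishes identically. So in all cases $\Delta_{N_L}=0$, and \eqref{eq:chain} is a chain of equalities. Lemma~\ref{lem:ritz} gives $\T\G_L\subset\G_L$, and Proposition~\ref{prop:rigid} applies.
\end{proof}

\section{Stability}
In this section $C$ denotes constants that depend only on $n$. We measure the distance between the first cluster and that of the ball by
\begin{equation}\label{eq:deficit}
\delta(\Omega):=\Delta_n+\sum_{j=1}^n(\lambda_j-\beta_j)^2=\Delta_n+\sum_{j=1}^n\Big(\mu_j-\frac1n\Big)^2 .
\end{equation}
No control of the Lipschitz character is needed below, because the spectral gap itself supplies the extension \eqref{eq:extension}.

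\begin{proposition}\label{prop:deficit}
We have $\A(\Omega)^2\leq C\,\delta(\Omega)$.
\end{proposition}
\begin{proof}
Normalize $|\Omega|=|B|$, where $B$ is the unit ball. Since $\A\leq2$, we may assume that $\mu_1\geq1/(2n)$. The field
\[
F:=\nabla\Phi_\Omega+x/n
\]
is harmonic and divergence-free in $\Omega$. By \eqref{eq:const}, its components satisfy $\nabla F_i=-(\T-\frac1n)e_i$.

\emph{The field $F$ is small.} Let $\theta_1\leq\dots\leq\theta_n$ be the eigenvalues of $\PP_1\T\PP_1$ on $\G_1$. They add up to one, by \eqref{eq:const} and $-\Delta\Phi_\Omega=1$. So $\sum_{j\leq n}(\theta_j-\mu_j)=\Delta_n\leq1$, and all terms of this sum are nonnegative. Splitting $\nabla F_i$ with the projection $\PP_1$ and using Lemma~\ref{lem:ritz}, we get
\[
\frac{\|\nabla F\|_\Omega^2}{|\Omega|}\leq\sum_{j=1}^n\Big(\theta_j-\frac1n\Big)^2+2n\Delta_n\leq C\delta(\Omega).
\]
Apply \eqref{eq:extension} to each $\nabla F_i$. We obtain a field $\tilde F$ on $\R^n$ that differs from $F$ in $\Omega$ by a constant vector. Moving the origin adds an arbitrary constant vector to $F$, so we choose the origin such that $\tilde F=F$ in $\Omega$, and we center $B$ there. The field $\tilde F$ decays at infinity, and Sobolev's inequality gives
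\begin{equation}\label{eq:small}
\|\tilde F\|_{L^{2n/(n-2)}(\R^n)}+\|\nabla\tilde F\|_{\R^n}\leq C\delta(\Omega)^{1/2}.
\end{equation}

\emph{A lower bound.} Put
\[
\Sigma:=\Omega\triangle B,\qquad\varphi:=\tfrac12(|x|^2-1),\qquad J:=\int_\Sigma|\varphi|\dd x=\frac12\Big(\int_\Omega|x|^2\dd x-\int_B|x|^2\dd x\Big).
\]
The set $\{|\varphi|<t\}$ has measure at most $Ct$ for $t\leq1$, and $|\Sigma|\leq2|B|$. Hence $|\Sigma|^2\leq CJ$. Symmetrizing the double integral and using the homogeneity of $G$, we find
\[
\int_\Omega F\cdot x\dd x=\frac1n\int_\Omega|x|^2\dd x-\frac{n-2}{2}\int_\Omega\int_\Omega G(x-y)\dd x\dd y .
\]
The right-hand side vanishes for $\Omega=B$, because $\nabla\Phi_B=-x/n$ in $B$. By the Riesz rearrangement inequality \cite[Thm.~3.7]{LL}, the double integral does not decrease when $\Omega$ is replaced by $B$. Therefore
\begin{equation}\label{eq:lower}
\int_\Omega F\cdot x\dd x\geq\frac2n\,J .
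\end{equation}

\emph{An upper bound.} We have $x=\nabla\varphi$, $\varphi=0$ on $\partial B$, and $\dv\tilde F=0$ in $\Omega$. Integration by parts in $B$ thus gives
\begin{equation}\label{eq:split}
\int_\Omega F\cdot x\dd x=\int(1_\Omega-1_B)\,\tilde F\cdot x\dd x-\int_{B\setminus\Omega}\varphi\,\dv\tilde F\dd x .
\end{equation}
Since $|\varphi|\leq\frac12$ in $B$, the last term is at most $C\|\nabla\tilde F\|_{\R^n}J^{1/2}$ in modulus. We split the other term using the shell $Z:=\{\frac12\leq|x|\leq2\}$. Outside $Z$ we have $|x|^2\leq C|\varphi|$, whence
\[
\int_{\Sigma\setminus Z}|\tilde F|\,|x|\dd x\leq C\|\tilde F\|_{L^2(\Sigma)}\,J^{1/2}.
\]
For $\omega\in S^{n-1}$, let $\ell(\omega)$ be the length of $\{r\in[\frac12,2]:r\omega\in\Sigma\}$, and let $M(\omega)$ be the supremum of $|\tilde F(r\omega)|$ over $r\in[\frac12,2]$. The integral of $|\varphi(r\omega)|$ over a subset of $[\frac12,2]$ of length $\ell$ is at least $\ell^2/C$, so $\|\ell\|_{L^2(S^{n-1})}^2\leq CJ$. The one-dimensional Sobolev inequality on each ray gives $\|M\|_{L^2(S^{n-1})}\leq C\|\tilde F\|_{H^1(Z)}$. Hence
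\[
\int_{\Sigma\cap Z}|\tilde F|\,|x|\dd x\leq C\int_{S^{n-1}}M\ell\dd\omega\leq C\|\tilde F\|_{H^1(Z)}\,J^{1/2}.
\]
The sets $\Sigma$ and $Z$ have measure at most $C$. By H\"older's inequality and \eqref{eq:small}, the right-hand side of \eqref{eq:split} is therefore at most $C(\delta(\Omega)J)^{1/2}$. Comparison with \eqref{eq:lower} yields $J\leq C\delta(\Omega)$, and so $|\Sigma|^2\leq C\delta(\Omega)$.
\end{proof}

\begin{theorem}\label{thm:stability}
Let $n\geq3$ and $s>1$. There are constants $c_n>0$ and $c_{n,s}>0$ such that every bounded connected Lipschitz domain $\Omega\subset\R^n$ satisfies
\begin{align}
\lambda_1(\Omega)&\geq\frac{n-2}{2n}+c_n\,\A(\Omega)^2,\label{eq:first}\\
\sum_{j=1}^N\lambda_j(\Omega)^s&\geq\sum_{j=1}^N\beta_j^s+c_{n,s}\,\A(\Omega)^2\qquad\text{for all }N>n.\label{eq:power}
\end{align}
\end{theorem}
\begin{proof}
Let $\epsilon:=\lambda_1-\beta_1=\frac1n-\mu_1$, so that $0\leq\epsilon\leq\frac1n$. We have $\mu_j\geq\frac1n-\epsilon$ and $\mu_1+\dots+\mu_n\leq1$. It follows that $\Delta_n\leq n\epsilon$ and that $|\mu_j-\frac1n|\leq n\epsilon$ for $j\leq n$. Thus $\delta(\Omega)\leq C\epsilon$, and Proposition~\ref{prop:deficit} gives \eqref{eq:first}.

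Let $f(t)=t^s$ on $[0,\frac12]$. By convexity,
\[
f(\lambda_j)-f(\beta_j)\geq f'(\beta_j)(\lambda_j-\beta_j).
\]
For $j\leq n$ we may add $c(\lambda_j-\beta_j)^2$ on the right, with $c=c(n,s)>0$, because $f$ is strictly convex and $f''(\beta_1)>0$. Summation by parts and Theorem~\ref{thm:sums} give
\[
\sum_{j=1}^Nf'(\beta_j)(\lambda_j-\beta_j)=\sum_{j=1}^{N-1}\big(f'(\beta_j)-f'(\beta_{j+1})\big)\Delta_j+f'(\beta_N)\Delta_N\geq\big(f'(\beta_n)-f'(\beta_{n+1})\big)\Delta_n .
\]
Since $\beta_n>\beta_{n+1}$, the difference of the two sums in \eqref{eq:power} is at least a positive multiple of $\delta(\Omega)$. Proposition~\ref{prop:deficit} completes the proof.
\end{proof}

We set $\|\K\|_{\mathfrak S_s(L^2(\Gamma))}=\infty$ when $\K$ is not compact in $L^2(\Gamma)$.

\begin{corollary}\label{cor:schatten}
For $s>n-1$,
\begin{equation}\label{eq:schatten}
\boxed{\ \|\K\|_{\mathfrak S_s(L^2(\Gamma))}^s\ \geq\ \sum_{j=0}^\infty\beta_j^s+c_{n,s}\,\A(\Omega)^2 .\ }
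\end{equation}
The series is the value of the left-hand side for a ball. In particular, \eqref{C1} and \eqref{C2} hold, with equality only for spheres. Moreover, $\K$ never belongs to $\mathfrak S_{n-1}(L^2(\Gamma))$.
\end{corollary}
\begin{proof}
Suppose that $\K$ is compact in $L^2(\Gamma)$. It is symmetric for the inner product \eqref{eq:ip}, which is continuous on $L^2(\Gamma)$. By the theorem of Krein and Lax \cite{Kre,Lax}, its extension to the completion $H^{-1/2}(\Gamma)$ is compact and has the same nonzero eigenvalues and eigenspaces. So the positive numbers $\lambda_j$ are eigenvalues in $L^2(\Gamma)$. Weyl's inequality between eigenvalues and singular values \cite[Chap.~1]{Sim} gives $\|\K\|_{\mathfrak S_s}^s\geq\sum_{j\geq0}\lambda_j^s$. Now let $N\to\infty$ in \eqref{eq:power}.

On the sphere, $\K$ is diagonal in an orthonormal basis of spherical harmonics, so the series is its Schatten sum. By \eqref{eq:ball} the series converges exactly when $s>n-1$. For $n=3$ it equals $2^{-s}\sum_{l\geq0}(2l+1)^{1-s}$, which is the right-hand side of \eqref{C2}.
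\end{proof}

\begin{remark}
The exponent $2$ in \eqref{eq:first} cannot be lowered. Let
\[
h(x)=\sum_ix_i^4-\frac{3}{n+2}|x|^4,\qquad\Omega_t=\{x:|x|<1+t\,h(\hat x)\}.
\]
The polynomial $h$ is harmonic of degree four, so $\A(\Omega_t)\geq c|t|$ for small $t$. By \eqref{eq:poincare}, the eigenvalues of $\T$ in $(0,1)$ are those of the form $\int_{\Omega_t}|\nabla u|^2$ relative to $\int_{\R^n}|\nabla u|^2$. After a pullback to the ball, both forms depend analytically on $t$. The sum of the $n$ eigenvalues near $\frac1n$ is therefore analytic in $t$ \cite[Chap.~VII]{Kato}. Their joint eigenspace carries the standard representation of the symmetry group of the cube, which is irreducible, so they coincide. Hence $\lambda_1(\Omega_t)$ is analytic in $t$. It is minimal at $t=0$, which gives $\lambda_1(\Omega_t)-\beta_1=O(t^2)$.
\end{remark}

\section{Polarization tensors and the Cosserat spectrum}\label{sec:further}
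We give one further application of each identity in \eqref{eq:equi}.

\subsection{Polarization tensors}
Let $\Omega$ have conductivity $\kappa>1$ in a background of conductivity one. Choose harmonic polynomials $u_1,\dots,u_{N_L}$ whose gradients form an orthonormal basis of $\G_L$. Let $v_i$ solve
\[
\dv\big((1+(\kappa-1)1_\Omega)\nabla v_i\big)=0\quad\text{in }\R^n,\qquad v_i-u_i\to0\quad\text{at infinity}.
\]
The matrix $M_L$ with entries $(\kappa-1)(\nabla v_i,\nabla u_j)_\Omega$ collects the harmonic combinations of the generalized polarization tensors up to order $L$ \cite{AK}.

\begin{theorem}\label{thm:gpt}
For every $L\geq1$,
\[
\tr M_L^{-1}\leq\frac{N_L}{\kappa-1}+r_L,
\]
with equality if and only if $\Omega$ is an ellipsoid.
\end{theorem}
\begin{proof}
The transmission condition gives $v_i=u_i-(\kappa-1)\psi(\gamma_\nu\nabla v_i)$, where the normal trace is taken from $\Omega$. Thus $M_L$ represents $\PP_L\mathsf A^{-1}\PP_L$, with $\mathsf A:=(\kappa-1)^{-1}+\T$. Write $\mathsf A$ in blocks with respect to $\G_L\oplus\G_L^\perp$. Then $M_L^{-1}$ represents the Schur complement $\mathsf A_{11}-\mathsf A_{12}\mathsf A_{22}^{-1}\mathsf A_{21}$. Its trace is at most $\tr\mathsf A_{11}$, with equality if and only if $\T\G_L\subset\G_L$. The inequality now follows from Lemma~\ref{lem:trace}, and the equality case from Lemma~\ref{lem:ellipsoid} and Proposition~\ref{prop:rigid}.
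\end{proof}

For $L=1$ this is the bound of \cite{Lip,CV} with the equality case of \cite{KM}.

\subsection{The Cosserat spectrum}
Let $\Delta_0$ be the Dirichlet Laplacian. The Cosserat operator $\mathsf S:=\dv\Delta_0^{-1}\nabla$ in $L^2(\Omega)$ satisfies $0\leq\mathsf S\leq1$, $\mathsf S1=0$ and
\[
(\mathsf Sp,p)_\Omega=\sup_{0\neq u\in H^1_0(\Omega)^n}\frac{(p,\dv u)_\Omega^2}{\|\nabla u\|_\Omega^2}.
\]
Let $\sigma_1\leq\sigma_2\leq\cdots$ be its min--max values on functions of zero mean. The first of them is the square of the inf-sup constant of the divergence. For a ball, $\sigma_j=\frac12-\beta_j$ \cite{Mik}. The link between $\mathsf S$ and conjugate harmonic functions that we use below is due to Friedrichs in the plane and to Velte in space; see \cite{Vel,CD}.

\begin{theorem}
For every $N\geq1$, the sum $\sigma_1+\dots+\sigma_N$ is largest for the ball. In particular $\sigma_1\leq1/n$, with equality only for balls.
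\end{theorem}
\begin{proof}
Let $\mathsf B$ be the orthogonal projection of $L^2(\Omega;\Lambda)$ onto $\M_{L+1}$. For $u\in H^1_0(\Omega)^n$, integration by parts shows that $\D u\perp\M_{L+1}$ and $\|\D u\|_\Omega=\|\nabla u\|_\Omega$. For scalar $p$ we thus have $(p,\dv u)_\Omega=-(p-\mathsf Bp,\D u)_\Omega$, and so
\[
(\mathsf Sp,p)_\Omega\leq\|p\|_\Omega^2-\|\mathsf Bp\|_\Omega^2 .
\]
Sum this over an orthonormal basis of the harmonic polynomials of degree at most $L$, chosen to contain a constant. This space contains the scalar part of every $U\in\M_{L+1}$. Hence the sum of the terms $\|\mathsf Bp\|_\Omega^2$ equals the sum of $\|U_0\|_\Omega^2$ over an orthonormal basis of $\M_{L+1}$, which is $r_{L+1}$ by \eqref{eq:equi}. Lemma~\ref{lem:ritz} and \eqref{eq:counts} give
\[
\sigma_1+\dots+\sigma_{N_L}\leq N_L+1-r_{L+1}=r_L .
\]
By \eqref{eq:ballsum}, this is the value for the ball. The other $N$ follow as in the proof of Theorem~\ref{thm:sums}.

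Suppose that $\sigma_1=1/n$, and place the centroid of $\Omega$ at the origin. The trace of $\mathsf S-\frac1n\geq0$ on the span of $x_1,\dots,x_n$ is then at most zero, so $\mathsf Sx_i=x_i/n$. On the other hand, $\mathsf Sx_i=\partial_iw$ with $w=\Delta_0^{-1}1$. Hence $w=|x|^2/(2n)+\mathrm{const}$. Since $w$ vanishes on $\Gamma$, the domain is a ball.
\end{proof}

\section{Conclusion}
With the single-layer inner product on the boundary, solutions of the Dirac equation are isometric to their Cauchy data, and the Neumann--Poincar\'e operator is read off from one of $2^n$ interchangeable components. A trace that depends on the shape is thereby bounded by a dimension that does not, and the bound is exact for ellipsoids. This gives the conjectures of Miyanishi and Suzuki in all dimensions, together with rigidity and stability.

The method controls sums of the largest eigenvalues and says nothing about the negative part of the spectrum. We also do not know whether the ball minimizes the first eigenvalue of each higher cluster, that is, whether $\lambda_{N_L+1}(\Omega)\geq\beta_{N_L+1}$ for all $L\geq1$.

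\end{document}
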